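# Lieb–Thirring inequalities for pseudodifferential operators with a real symbol.

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the Lieb–Thirring inequalities hold for the Weyl quantization of every real symbol whose derivatives of order at least four are bounded, once the spectrum is shifted by the $O(h^2)$ error of the Fefferman–Phong inequality. The range of exponents $\gamma\ge 1/2$ is optimal, and for $\gamma\ge3/2$ the constant is arbitrarily close to the classical one. We deduce explicit lower bounds, in every dimension, for second order symbols of variable sign.

2020 Mathematics Subject Classification: Primary 35S05; Secondary 35P15, 81Q10, 81S30.

## 1. Introduction.

Let $F$ be a real smooth function on $\mathbb R^{2d}$ such that
$$[F]_N=\max_{4\le|\alpha|\le N}\ \sup|\partial^\alpha F|$$
is finite for every $N\geq4$. Its Weyl quantization
$$Op_h(F)u(x)=(2\pi h)^{-d}\int_{\mathbb R^{2d}}e^{\frac ih(x-y)\cdot\xi}\,F\Big(\frac{x+y}2,\xi\Big)u(y)\,dy\,d\xi$$
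is symmetric on $\mathcal S(\mathbb R^d)$. For a symmetric operator $A$, we denote by $\lambda_1(A)\le\lambda_2(A)\le\dots$ the min-max values of its quadratic form, and we set
$$T_\gamma(A)=\sum_j\lambda_j(A)_-^\gamma,\qquad t_-=\max(-t,0).$$
For a self-adjoint operator this is the trace of $A_-^\gamma$.

The Fefferman–Phong inequality [F-P1], in the form due to Bony [BO] (see also [BK]), provides constants $C$ and $N$ such that, for $0<h\le1$,
$$F\ge0\quad\Longrightarrow\quad Op_h(F)\ge-Ch^2[F]_N.\tag{1.1}$$
Less is known when $F$ changes sign. Melin's inequality [M] allows negative values of size $h$. Fefferman and Phong proposed that lower bounds should depend only on the means of the symbol over canonical images of the unit cube (see [F-P3], [F], [L-N]). Lerner and Nourrigat [L-N] proved results of this kind for magnetic Schrödinger operators and for $d=1$. For nonnegative subelliptic symbols, the eigenvalues are estimated up to multiplicative constants in [F-P2] and [F]. For radial nondecreasing symbols, Amour, Jager and Nourrigat [A-J-N] bound the operator from below by an explicit mean of the symbol.

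For the particular symbols $|\xi|^2+V(x)$, the Lieb–Thirring inequality [L-T] controls the whole negative spectrum by $h^{-d}\int F_-^\gamma$. For a general symbol with bounded derivatives and $\gamma\ge1$, the Berezin–Lieb inequality ([BE], [LI]) gives such a bound for $T_\gamma(Op_h(F)+Ch)$, which is the accuracy of the sharp Gårding inequality. Our purpose is to reach the accuracy of (1.1), with no assumption on the sign or on the structure of $F$.

The constants come from dimension one. Set $c_\gamma=\int_{\mathbb R}(s^2-1)_-^\gamma\,ds$. Let $R_\gamma\geq1$ be the smallest number such that
$$T_\gamma\Big(-\frac{d^2}{dx^2}-\mathcal V(x)\Big)\le R_\gamma\,\frac{c_\gamma}{2\pi}\int_{\mathbb R}{\rm Tr}\,\mathcal V(x)^{\gamma+1/2}\,dx\tag{1.2}$$
for every continuous, compactly supported function $\mathcal V$ whose values are nonnegative compact operators on a separable Hilbert space. It is known that $R_\gamma=1$ for $\gamma\ge3/2$ [L-W], that $R_\gamma\le2$ for $\gamma\ge1/2$ [H-L-W], and that $R_1\le1.456$ [F-H-J-N]. The preprint [O], which we do not use, computes the constant for $1/2<\gamma<3/2$. We set
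$$R_{\gamma,d}=\prod_{j=0}^{d-1}R_{\gamma+j/2}.$$
Thus $R_{\gamma,d}\le4$ for $\gamma\ge1/2$, $R_{\gamma,d}=R_\gamma$ for $\gamma\ge1$, and $R_{\gamma,d}=1$ for $\gamma\ge3/2$.

**Theorem 1.1** *Let $d\ge1$, $\gamma\ge1/2$ and $R>R_{\gamma,d}$. There exist $C$ and $N$, depending only on $d,\gamma,R$, such that, for every real smooth $F$ whose derivatives of order at least four are bounded, and for every $h\in(0,1]$,*
$$T_\gamma\Big(Op_h(F)+Ch^2[F]_N\Big)\ \le\ R\,(2\pi h)^{-d}\int_{\mathbb R^{2d}}F(X)_-^\gamma\,dX.\tag{1.3}$$

We write $F^w=Op_1(F)$. By a Hörmander metric we mean a slowly varying, $\sigma$-temperate metric $g$ such that $h_g=(\sup g/g^\sigma)^{1/2}\le1$ ([HO], Chapter 18). The next result applies in particular to the class $S^2_{1,0}$.

**Theorem 1.2** *Let $g$ be a Hörmander metric, $\gamma\ge1/2$ and $R>R_{\gamma,d}$. For every real $F\in S(h_g^{-2},g)$,*
$$T_\gamma\big(F^w+C\Vert F\Vert_N\big)\le R\,(2\pi)^{-d}\int F_-^\gamma\,dX.$$
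*Here $\Vert F\Vert_N$ is the largest of the seminorms of order at most $N$, and $C,N$ depend only on $d,\gamma,R$ and on the structure constants of $g$.*

Let $Q=[0,1]^{2d}$ and let $\sigma$ be the symplectic form. A *box* is the image of $Q$ under a smooth embedding $\varphi$ such that $\varphi^*\sigma=h\sigma$. For $m\ge2$, we call it *$m$-tame* if $|\partial^\alpha\varphi|\le h$ for $|\alpha|=m$. Bounds of the form $|\partial^\alpha\varphi|\le C_\alpha h^{\delta|\alpha|}$, like those used for the testing boxes of [F], imply this for large $m$ and small $h$.

**Theorem 1.3** *(i) Let $R>R_1$ and $v=(2\pi h)^d/R$. With $F,h,C,N$ as in Theorem 1.1 for $\gamma=1$, one has, for all $n\ge1$,*
$$\frac1n\sum_{j=1}^n\lambda_j\big(Op_h(F)\big)\ \ge\ \inf_{|E|=nv}\frac1{|E|}\int_EF\,dX\ -\ Ch^2[F]_N,\tag{1.4}$$
*where $E$ runs over the bounded measurable sets.*

*(ii) If the mean of $F$ on every box is nonnegative, then $Op_h(F)\ge-Ch^2[F]_N$, where $C,N$ depend only on $d$. Likewise, if $h=1$ and a real $F\in S^2_{1,0}$ has a nonnegative mean on every box, then $F^w\ge-C\Vert F\Vert_N$.*

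*(iii) For $d\ge2$, tame boxes do not suffice in the first assertion of (ii). Given $m\ge2$ and $A\ge1$, there is a smooth periodic $V$ such that, for all $h\in(0,1]$, the symbol $F=|\xi|^2+h^2V(x)$ has a nonnegative mean on every $m$-tame box, while $\lambda_1(Op_h(F))\le-Ah^2$.*

By duality, every Wigner function can be replaced by a bounded nonnegative density with an error $O(h^2)$. The usual Gaussian smoothing gives an error $O(h)$.

**Theorem 1.4** *Let $R,C,N$ be as in Theorem 1.3 (i), let $h\in(0,1]$, and let $\Gamma$ be a trace class operator with $0\le\Gamma\le I$. There is a function $p$ with $0\le p\le R(2\pi h)^{-d}$ and $\int p={\rm Tr}\,\Gamma$ such that, for all real $F\in C_0^\infty(\mathbb R^{2d})$,*
$$\Big|{\rm Tr}\big(\Gamma\,Op_h(F)\big)-\int Fp\,dX\Big|\le Ch^2[F]_N\,{\rm Tr}\,\Gamma.\tag{1.5}$$

**Remarks**

1 - For $F\ge0$, (1.3) is (1.1). For $F=|\xi|^2+V(x)$ with $V\in C_0^\infty$, a symplectic dilation makes $[F]_N$ arbitrarily small, and (1.3) becomes the Lieb–Thirring inequality, with the sharp constant of [L-W] when $\gamma\ge3/2$.

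2 - The error $h^2$ is optimal, since $Op_h(x_1^2\xi_1^2)=Op_h(x_1\xi_1)^2-h^2/4$. Weyl's law excludes $R<1$. The theorem fails for $0<\gamma<1/2$ in every dimension, as shown in Section 3. We do not know whether $R=1$ itself is allowed for $\gamma\ge3/2$.

3 - Since $[F-t]_N=[F]_N$, one may apply (1.3) to $F-t$ with $\gamma=3/2$ and integrate against $e^{-\beta t}dt$. For every $R>1$ this gives a Golden–Thompson inequality, with $C,N$ independent of $\beta>0$:
$$\sum_je^{-\beta\lambda_j(Op_h(F))}\le R\,e^{C\beta h^2[F]_N}\,(2\pi h)^{-d}\int e^{-\beta F}dX.$$

4 - For the radial symbols of [A-J-N], the infimum in (1.4) is the mean over a centred ball. The condition in Theorem 1.3 (ii) is sufficient but not necessary, as the symbol $x_1^2+\xi_1^2-h$ shows.

The proof uses (1.1) and (1.2). It combines the Calderón–Zygmund decomposition and the induction on the dimension of Fefferman and Phong, as presented in [HO] and [BO], with the method of operator-valued potentials and gauge transformations of Laptev and Weidl [L-W].

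## 2. Proof of Theorem 1.1.

Set $F_h(X)=F(h^{1/2}X)$. Then $Op_h(F)$ is unitarily equivalent to $F_h^w$, and $[F_h]_N\le h^2[F]_N$, so we may take $h=1$. We shall prove the following statement by induction on $d$.

$(P_d)$ *Let $\gamma\ge1/2$ and $R>R_{\gamma,d}$. For every set of real symbols on which each seminorm $[F]_N$ is bounded, there is $M\geq0$ such that $T_\gamma(F^w+M)\le R(2\pi)^{-d}\int F_-^\gamma$ for all $F$ in the set.*

This implies the theorem. Otherwise, for each $n\geq4$, some $F_n$ would violate (1.3) with $h=1$ and $C=N=n$. By monotone convergence it would still do so with $[F_n]_n$ replaced by a slightly larger number $s_n$, and the symbols $F_n/s_n$ would contradict $(P_d)$. The statement $(P_0)$ is trivial, with $L^2(\mathbb R^0)=\mathbb C$ and $R_{\gamma,0}=1$. From now on, all bounds are uniform over the set of symbols considered.

We need two standard tools. First, if $A\ge\sum J_\nu^*A_\nu J_\nu$ as quadratic forms, with $A_\nu$ self-adjoint and $\sum J_\nu^*J_\nu\le\Lambda$, then
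$$T_\gamma(A)\le\Lambda^\gamma\sum_\nu T_\gamma(A_\nu).\tag{2.1}$$
Indeed, $A\ge-J^*BJ$, where $J=(J_\nu)$ and $B=\bigoplus(A_\nu)_-$, and the $j$-th singular value of $J^*BJ$ is at most $\Lambda$ times that of $B$.

Second, for an order function $m$, let $S(m)$ be the class of symbols all of whose derivatives are $O(m)$. The remainder of order $k$ in the composition formula
$$a\#b=ab+\frac1{2i}\{a,b\}+\cdots$$
is an oscillatory integral involving only $\nabla^ka$ and $\nabla^kb$ (see [Z], Chapter 4). Hence
$$\nabla^ka\in S(m_1),\ \ \nabla^kb\in S(m_2)\quad\Longrightarrow\quad a\#b-(\hbox{first $k$ terms})\in S(m_1m_2).\tag{2.2}$$
Symbols in $S(1)$ define bounded operators. These facts, like the calculus of [HO], also hold for symbols whose values are bounded operators between Hilbert spaces.

After localization, a new parameter $\hbar\in(0,1]$ will appear. We say that a function, which may depend on $\hbar$, belongs to $\mathcal C^k$ if
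$$|\partial^\alpha a|\le C_\alpha\,\hbar^{-\max(|\alpha|-k,0)/2}\qquad\hbox{for all }\alpha.$$
By the formulas of Leibniz and Faà di Bruno, for $k\ge1$ this class is stable under products, compositions and the implicit function theorem. The dilation by $\hbar^{1/2}$ gives the following properties.

(a) If $\nabla^ka$ and $\nabla^kb$ are in $\mathcal C^0$, the first $k$ terms of the composition formula give $Op_\hbar(a)Op_\hbar(b)$ up to $O(\hbar^k)$ in norm.

(b) If $a\in\mathcal C^1$, then $\Vert Op_\hbar(a)\Vert\le\sup|a|+C\hbar^{1/2}$, by comparison with the anti-Wick operator.

(c) If $0\le a\in\mathcal C^4$, then $Op_\hbar(a)\ge-C\hbar^2$, by (1.1).

The theorem will follow from the next proposition, in which $B_r$ is the ball of radius $r$ centred at the origin of $\mathbb R^{2d}$.

**Proposition 2.1** *Assume $(P_{d-1})$. Let $\gamma\ge1/2$, $R>R_{\gamma,d}$ and $r_0>0$. Consider real functions $f$ which satisfy given $\mathcal C^4$ bounds on $B_{r_0}$ and*
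$$\max_{0\le k\le3}|\nabla^kf(0)|=1.\tag{2.3}$$
*There is $r\in(0,r_0/4]$ with the following property. Let $\varepsilon,\eta>0$. Let $\psi$ vary in a bounded subset of $C_0^\infty$, with $0\le\psi\le1$, and let $U\subset B_{2r}$ be a measurable set containing every point at distance at most $3\varepsilon$ from ${\rm supp}\,\psi$. Then there are $\delta>0$ and $M\geq0$, independent of $f,\psi,U$, such that, for $\hbar\le\delta$,*
$$T_\gamma\big(Op_\hbar(\psi^2f)+M\hbar^2\big)\le(2\pi\hbar)^{-d}\Big(R\int_Uf_-^\gamma+\eta\int_{B_{r_0}}f_-^\gamma\Big).\tag{2.4}$$

*Proof of Proposition 2.1.* Fix $\omega\in(0,1/4)$ such that
$$R_{\gamma,d}\,(1+\omega)^{5/2}(1-3\omega)^{-1/2}\le R.\tag{2.5}$$
Below we choose $r$ first, then a number $\kappa\in(0,r^2]$ depending on $\varepsilon$, and finally $\delta$ and $M$. If $f\ge0$ on $B_{2r}$, the left side of (2.4) vanishes for large $M$, by (c). Two cases remain.

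*First case: $f<-\kappa$ at some point of $B_{r_0}$.* Since $\nabla f$ is bounded, $\int_{B_{r_0}}f_-^\gamma$ is bounded from below by a positive constant depending on $\kappa$. Set $a=\psi^2f$ and $A=Op_\hbar(a)$. As $R\ge1$, it is enough to check that, uniformly as $\hbar\to0$,
$$(2\pi\hbar)^dT_\gamma(A)=\int a_-^\gamma+o(1).\tag{2.6}$$
By (2.2), used with rapidly decreasing weights, $(2\pi\hbar)^d\,{\rm Tr}\,A^k=\int a^k+O(\hbar)$ for each $k\ge1$. The operator $(1+|x|^2+|\hbar D|^2)^{4d+4}A$ is uniformly bounded, so that
$${\rm Tr}\,|A|^{1/4}\le C\sum_{\alpha\in\mathbb N^d}(1+\hbar|\alpha|)^{-d-1}\le C'\hbar^{-d}.$$
On a bounded interval, $t_-^\gamma$ can be approximated by polynomials vanishing at $0$, with an error bounded by an arbitrarily small multiple of $|t|^{1/4}$. This proves (2.6).

*Second case: $f\ge-\kappa$ on $B_{r_0}$, and $f(Y_0)<0$ for some $Y_0\in B_{2r}$.* Since $\kappa\le r^2$, Taylor's formula with a step of length $r$ gives $|\nabla f(Y_0)|\le Cr$. Hence $|f(0)|+|\nabla f(0)|\le Cr$.

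There is $c>0$ such that, for all small $r$, the Hessian of $f$ at $0$ has an eigenvalue $2e$ with $e\ge c$. Otherwise, Ascoli's theorem would give a $C^3$ limit $f\ge0$ satisfying (2.3), $f(0)=0$ and $\nabla^2f(0)\le0$. This is impossible, because all the derivatives of order at most three of such a function vanish at $0$.

The unitary group acts symplectically on $\mathbb R^{2d}$ and transitively on its spheres. We may therefore assume that $\partial_{\xi_1}^2f(0)=2e$. Write the variables as $(\xi_1,Z)$, where $Z=(x_1,Y')$ and $Y'\in\mathbb R^{2d-2}$. For $|Z|\le3r$ we have $|\partial_{\xi_1}f(0,Z)|\le C_0r$. We fix $r$ so small that the cylinder
$$\Omega=\{|\xi_1|\le(3+C_0/c)r,\ \ |Z|\le3r\}$$
lies in $B_{r_0}$, and that $|\frac12\partial_{\xi_1}^2f-e|\le\omega e$ on $\Omega$.

In $\Omega$, the equation $\partial_{\xi_1}f=0$ has a unique solution $\xi_1=\theta(Z)$, and $\theta\in\mathcal C^3$. Set $V(Z)=f(\theta(Z),Z)$. Then $V\ge-\kappa$. Since $\nabla V=(\nabla_Zf)(\theta(Z),Z)$, we have $V\in\mathcal C^4$. Taylor's formula gives, on $\Omega$,
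$$f=q^2+V,\qquad q=b\,(\xi_1-\theta),\qquad b^2=\int_0^1(1-s)\,\partial_{\xi_1}^2f\big(\theta+s(\xi_1-\theta),Z\big)\,ds,\tag{2.7}$$
where $b>0$, $b\in\mathcal C^2$ and $(1-\omega)e\le b^2\le(1+\omega)e$.

The distance from $(\theta(Z),Z)$ to ${\rm supp}\,\psi$ is a uniformly Lipschitz function of $Z$. By mollification, we find a function $\zeta(Z)$ with values in $[0,1]$ and uniformly bounded derivatives, equal to $1$ where this distance is at most $\varepsilon$ and to $0$ where it is at least $2\varepsilon$. The function $W=\zeta V$, extended by zero, belongs to $\mathcal C^4$. We now take
$$\kappa=\min(r^2,\ \omega c\,\varepsilon^2/2).$$

This choice has two consequences. First,
$$\omega q^2+V-W\ge0\quad\hbox{on }{\rm supp}\,\psi.\tag{2.8}$$
Indeed, at a point of ${\rm supp}\,\psi$ where $\zeta<1$, one has $|\xi_1-\theta|>\varepsilon$, hence $\omega q^2\ge\kappa\geq W-V$. Second, suppose that $W(Z)<0$. Then $V(Z)\le W(Z)$, and the interval of those $\xi_1$ for which $(1+\omega)e(\xi_1-\theta)^2+V<0$ has half-length at most $\varepsilon$. The corresponding points $(\xi_1,Z)$ lie in $U$. Integrating over this interval, and then in $Z$, we get
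$$\int_Uf_-^\gamma\ \ge\ \frac{c_\gamma}{\sqrt{(1+\omega)e}}\int W_-^{\gamma+1/2}\,dZ.\tag{2.9}$$

We now compare $Op_\hbar(\psi^2f)$ with a Schrödinger operator in the variable $x_1$. Let $\tilde\theta$ be the product of $\theta$ with a cutoff function supported in $|Z|<3r$ and equal to $1$ for $|Z|\le2r$. Set
$$\Psi=Op_\hbar(\psi),\qquad L=Op_\hbar(\xi_1-\tilde\theta),\qquad H=(1-3\omega)e\,L^2+Op_\hbar(W).$$
We have
$$\psi^2f=(1-\omega)(\psi q)^2+\psi^2W+\psi^2\big(\omega(f-V)+V-W\big).$$
The last term belongs to $\mathcal C^4$ and is nonnegative by (2.8), so (c) applies to it. To the first two terms we apply (a). The Poisson brackets cancel, and we obtain
$$Op_\hbar(\psi^2f)\ge(1-\omega)\,Op_\hbar(\psi q)^2+\Psi\,Op_\hbar(W)\,\Psi-C\hbar^2.$$
Let $\zeta_1$ be a cutoff function with values in $[0,1]$, supported inside $\Omega$ and equal to $1$ on $B_{2r}$. By (a) with $k=1$,
$$L\Psi=Op_\hbar(\zeta_1/b)\,Op_\hbar(\psi q)+O(\hbar).$$
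Using (b) and $b^2\ge(1-\omega)e$, we deduce that, for small $\hbar$,
$$(1-2\omega)e\,\Vert L\Psi u\Vert^2\le\Vert Op_\hbar(\psi q)u\Vert^2+C\hbar^2\Vert u\Vert^2.$$
Consequently,
$$Op_\hbar(\psi^2f)\ge\Psi H\Psi-C\hbar^2.\tag{2.10}$$

The symbols $\tilde\theta$ and $W$ do not depend on $\xi_1$. Their quantizations act on $L^2(\mathbb R;L^2(\mathbb R^{d-1}))$ as multiplications by bounded self-adjoint operators $\Theta(x_1)$ and $\mathcal W(x_1)$, which are norm continuous and compactly supported in $x_1$. Let $G(x_1)$ be the unitary solution of $\hbar D_{x_1}G=\Theta G$ with $G(0)=I$. Then $G^*LG=\hbar D_{x_1}$. For every $M_1\ge0$, it follows that
$$G^*(H+M_1\hbar^2)G\ \ge\ (1-3\omega)e\,\hbar^2D_{x_1}^2-G^*\big(\mathcal W+M_1\hbar^2\big)_-G.$$
Since $W\in\mathcal C^4$, the statement $(P_{d-1})$ applies to the symbols $\hbar^{-2}W(x_1,\hbar^{1/2}\,\cdot\,)$, with the exponent $\gamma+1/2$. It provides $M_1$, independent of $x_1$, such that
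$${\rm Tr}\big(\mathcal W(x_1)+M_1\hbar^2\big)_-^{\gamma+1/2}\le\frac{(1+\omega)R_{\gamma+1/2,\,d-1}}{(2\pi\hbar)^{d-1}}\int W(x_1,Y')_-^{\gamma+1/2}\,dY'.$$
Conjugation by $G(x_1)$ does not change this trace. Hence (1.2), after a dilation in $x_1$, and (2.9) give
$$T_\gamma(H+M_1\hbar^2)\le\frac{(1+\omega)R_{\gamma,d}\,c_\gamma}{(2\pi\hbar)^d\sqrt{(1-3\omega)e}}\int W_-^{\gamma+1/2}dZ\le\frac{(1+\omega)^{3/2}R_{\gamma,d}}{(2\pi\hbar)^d\sqrt{1-3\omega}}\int_Uf_-^\gamma.$$
By (2.10), $Op_\hbar(\psi^2f)+M\hbar^2\ge\Psi(H+M_1\hbar^2)\Psi$ for large $M$. By (b), $\Vert\Psi\Vert^{2\gamma}\le1+\omega$ for small $\hbar$. The inequality (2.4) now follows from (2.1) and (2.5). $\square$

To add up these estimates without spoiling the constant, we need a partition of unity whose overlaps carry little of the measure $F_-^\gamma dX$. We consider two situations.

(A) $g$ is a Hörmander metric and $F\in S(h_g^{-2},g)$ is real.

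(B) $g=\rho^{-2}|dX|^2$, where $\rho\ge1$, and $F$ is real, with
$$\rho(Y)\le C\big(\rho(X)+|X-Y|\big),\qquad|\partial^\alpha F|\le C_\alpha\,\rho^{\max(4-|\alpha|,0)}.\tag{2.11}$$

In (B), the first inequality shows that $\rho$ is an order function and that $g$ is a Hörmander metric, with $h_g=\rho^{-2}$.

Let $B(X,r)$ be the ball of centre $X$ and radius $r$ for $g_X$. Fix $r_0>0$ so small that $g_Y$ and $g_X$ are uniformly equivalent for $Y\in B(X,2r_0)$. Given $r\le r_0/4$, there is a sequence $(X_\nu)_{\nu\ge1}$ such that the balls $B(X_\nu,r)$ cover $\mathbb R^{2d}$, and no point lies in more than $K=K(r)$ of the balls $B(X_\nu,r_0)$ ([HO], Lemma 18.4.4).

**Lemma 2.2** *Assume (A) or (B), and $\int F_-^\gamma<\infty$. Let $r\le r_0/4$ and $\eta>0$. There is $\varepsilon>0$ such that the following holds for all sufficiently small $\delta$, with $\mathcal I=\{\nu:h_g(X_\nu)\le\delta\}$. For $\nu\in\mathcal I$ there are measurable sets $U_\nu\subset B(X_\nu,2r)$ and functions $0\le\psi_\nu\le1$, bounded in $S(1,g)$ independently of $\delta$, such that $U_\nu$ contains every point at $g_{X_\nu}$-distance at most $3\varepsilon$ from ${\rm supp}\,\psi_\nu$, and*
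$$\sum_{\nu\in\mathcal I}\int_{U_\nu}F_-^\gamma\le(1+\eta)\int F_-^\gamma.\tag{2.12}$$
*Moreover, there is $C_\delta$ such that, for all $M\ge0$,*
$$T_\gamma(F^w+C_\delta+2M)\le(1+\eta)\sum_{\nu\in\mathcal I}T_\gamma\big((\psi_\nu^2F)^w+M\big).\tag{2.13}$$

*Proof of Lemma 2.2.* The indices $\mu,\nu$ run over $\mathcal I$. Set $d_\nu(X)=g_{X_\nu}(X-X_\nu)^{1/2}$. Choose an integer $n\ge K/\eta$ and set $w=r/(3n)$. Divide $\{r\le d_\nu<2r\}$ into $n$ shells of width $3w$. One of them,
$$S_\nu=\{s_\nu\le d_\nu<s_\nu+3w\},$$
carries at most the fraction $1/n$ of $\int_{B(X_\nu,2r)}F_-^\gamma$. Hence $\sum\int_{S_\nu}F_-^\gamma\le\eta\int F_-^\gamma$. Set
$$U_\nu=\{d_\nu<s_\nu+3w\}\setminus\bigcup_{\mu<\nu}\{d_\mu<s_\mu\}.$$
The sets $U_\nu\setminus S_\nu$ are disjoint, which proves (2.12).

Let $\vartheta_\nu$ be a fixed smooth function of $d_\nu-s_\nu$, equal to $\pi/2$ for $d_\nu\le s_\nu+w$ and to $0$ for $d_\nu\ge s_\nu+2w$. The functions
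$$\chi_\nu=\sin\vartheta_\nu\prod_{\mu<\nu}\cos\vartheta_\mu,\qquad\chi_0=\prod_\mu\cos\vartheta_\mu$$
satisfy $\chi_0^2+\sum\chi_\nu^2=1$. Since the overlap is bounded, $\chi_0$ and the $\ell^2$-valued symbol $\chi=(\chi_\nu)$ are bounded in $S(1,g)$, independently of $\delta$. The metrics of two balls which meet are uniformly equivalent. Hence, if $\varepsilon$ is a small multiple of $w$, the set $U_\nu$ contains the points at distance at most $4\varepsilon$ from ${\rm supp}\,\chi_\nu$. By mollification we choose $\psi_\nu$ equal to $1$ on ${\rm supp}\,\chi_\nu$ and supported within distance $\varepsilon$ of this set.

The symbols $\chi$ and $1-\chi_0$ are supported where $h_g\le C\delta$, so they are also bounded in $S(\delta/h_g,g)$. Therefore $\chi^*\#\chi-|\chi|^2$ and $\chi_0\#\chi_0-\chi_0^2$ are $O(\delta)$ in $S(1,g)$, and
$$\sum(\chi_\nu^w)^2\le1+C\delta.\tag{2.14}$$

Let $\mathbf F$ be the diagonal matrix with entries $F_\nu=\psi_\nu^2F$. The leading term of $\chi^*\#\mathbf F\#\chi$ is $(1-\chi_0^2)F$. The term of order one is
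$$\frac1{2i}\sum_\nu\big(\{\chi_\nu,F_\nu\chi_\nu\}+\chi_\nu\{F_\nu,\chi_\nu\}\big)=0.$$
In situation (A), the remainder lies in $S(1,g)$. In situation (B), it lies in $S(1)$ by (2.2), because $\nabla^k\chi\in S(\rho^{-k})$ and $\nabla^k\mathbf F\in S(\rho^{4-k})$ for $k\le2$. Finally, $h_g\ge\delta/C$ on the support of $\chi_0$, so that $(\chi_0^2F)^w$ is bounded by a constant depending on $\delta$. When $C\delta\le1$ in (2.14), we obtain
$$F^w+C_\delta+2M\ \ge\ \sum\chi_\nu^w\,(F_\nu^w+M)\,\chi_\nu^w.$$
For small $\delta$, (2.13) follows from (2.1) and (2.14). $\square$

*End of the proof of Theorem 1.1.* Assume $(P_{d-1})$, and let $F$ be as in $(P_d)$. We may suppose that $\int F_-^\gamma<\infty$. Set
$$\rho(X)=\max\Big(1,\ \max_{0\le k\le3}|\nabla^kF(X)|^{1/(4-k)}\Big).$$
Since $\nabla^4F$ is bounded, Taylor's formula gives $|\nabla^kF(Y)|\le C(\rho(X)+|X-Y|)^{4-k}$ for $k\le3$. Thus (2.11) holds, and we are in situation (B).

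If $\rho_\nu=\rho(X_\nu)>1$, the function
$$f_\nu(Y)=\rho_\nu^{-4}F(X_\nu+\rho_\nu Y)$$
satisfies (2.3), and it belongs to $\mathcal C^4$ on $B_{r_0}$ for $\hbar=\rho_\nu^{-2}$. Its bounds do not depend on the choice of the point $X_\nu$. The operator $(\psi_\nu^2F)^w$ is unitarily equivalent to $\hbar^{-2}Op_\hbar(\psi^2f_\nu)$, where $\psi(Y)=\psi_\nu(X_\nu+\rho_\nu Y)$.

Choose $R'\in(R_{\gamma,d},R)$, and then $\eta>0$ such that $(1+\eta)\big((1+\eta)R'+\eta\big)\le R$. Let $r$ be given by Proposition 2.1 for $R'$. Lemma 2.2 then determines $\varepsilon$ and the bounds on the $\psi_\nu$. We apply Proposition 2.1 with $\eta/K$ in place of $\eta$, and we take $\delta<1$ small enough for both statements. In the original variables, (2.4) reads
$$T_\gamma\big((\psi_\nu^2F)^w+M\big)\le(2\pi)^{-d}\Big(R'\int_{U_\nu}F_-^\gamma+\frac\eta K\int_{B(X_\nu,r_0)}F_-^\gamma\Big),\qquad\nu\in\mathcal I.$$
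Summing, and using (2.12) and (2.13), we get
$$T_\gamma(F^w+C_\delta+2M)\le R\,(2\pi)^{-d}\int F_-^\gamma.$$
This is $(P_d)$. $\square$

## 3. Proofs of Theorems 1.2, 1.3 and 1.4.

*Proof of Theorem 1.2.* As at the beginning of Section 2, it suffices to find a uniform shift when all the seminorms of $F$ and the structure constants of $g$ are bounded. Apply Lemma 2.2 in situation (A), with $r=r_0/4$, and set $h_\nu=h_g(X_\nu)$. In suitable linear symplectic coordinates, $g_{X_\nu}\le h_\nu|dX|^2$ ([HO], Lemma 18.6.4). In these coordinates,
$$|\nabla^k(\psi_\nu^2F)|\le C_k\,h_\nu^{k/2-2}\le C_k\qquad(k\ge4).$$
Let $R'\in(R_{\gamma,d},R)$. By symplectic invariance and $(P_d)$, there is $M$ such that, for all $\nu\in\mathcal I$,
$$T_\gamma\big((\psi_\nu^2F)^w+M\big)\le R'(2\pi)^{-d}\int_{U_\nu}F_-^\gamma.$$
We conclude by (2.12) and (2.13), having chosen $\eta$ such that $(1+\eta)^2R'\le R$. $\square$

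*Proof of Theorem 1.3 (i).* Let $J$ be the infimum of $\int_EF$ over the bounded sets of measure $nv$. We may assume that $J>-\infty$. Then
$$t=\sup\big\{s:\ |\{F<s\}|\le nv\big\}$$
is finite. For every ball $B$ and every $\varepsilon>0$, there is a bounded set $E$ of measure $nv$ such that $B\cap\{F<t\}\subset E\subset\{F<t+\varepsilon\}$. Hence $J\le nv(t+\varepsilon)-\int_B(F-t)_-$, and so $\int(F-t)_-\le nvt-J$. Theorem 1.1, applied to $F-t$ with $\gamma=1$, gives
$$\sum_{j=1}^n\Big(t-\lambda_j(Op_h(F))-Ch^2[F]_N\Big)\le\frac1v\int(F-t)_-\le nt-\frac Jv.$$
This is (1.4).

*Proof of (ii).* We use Katok's Basic Lemma [K]. If two compact subsets $E_1,E_2$ of an open ball have the same measure, then, for every $\varepsilon>0$, there is a canonical diffeomorphism $\tau$, equal to the identity outside the ball, such that $|\tau(E_1)\triangle E_2|<\varepsilon$.

Since $F$ is locally bounded, the hypothesis on boxes thus implies that $\int_EF\ge0$ for every bounded measurable set $E$ of measure $h^d$. The first assertion follows from (i), with $n=1$ and $R=(2\pi)^d>R_1$.

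For $F\in S^2_{1,0}$, we repeat the proof of (i) with Theorem 1.2 in place of Theorem 1.1. Here $t\ge0$ because $J\ge0$, and $t\le\sup_{|\xi|\le1}|F|$ because the set $\{|\xi|\le1\}$ has infinite measure. Hence $\Vert F-t\Vert_N\le C\Vert F\Vert_N$, which gives the result.

*Proof of (iii).* We look for $V=V_0-2A$, with $V_0\ge0$. If the mean of $F$ on an $m$-tame box $\varphi(Q)$ is negative, then
$$\int_Q|\xi\circ\varphi|^2<2Ah^2,\qquad\int_{\varphi(Q)}V_0(x)\,dx\,d\xi<2A\,h^d.\tag{3.1}$$
The first inequality and the bound on the derivatives of order $m$ give, by interpolation, $|\nabla(\xi_j\circ\varphi)|\le C_1h$ on $Q$. The constant $C_1$ depends only on $A$, $m$ and $d$. Set $\ell=1/(5dC_1)$.

Up to its sign, the pull-back of $\partial_{x_j}$ by $\varphi$ is $h^{-1}$ times the Hamiltonian field of $\xi_j\circ\varphi$. Its length is therefore at most $C_1$. Following the flows of these fields from $Q'=[1/4,3/4]^{2d}$, we see that
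$$\varphi(Q')+(y,0)\subset\varphi(Q)\qquad\hbox{for all }y\in[0,\ell]^d.$$
Suppose that $V_0$ is $\ell\mathbb Z^d$-periodic, with mean $2A\cdot4^d$. Averaging over $y$ gives
$$\int_{\varphi(Q)}V_0\ge2A\cdot4^d\,|\varphi(Q')|=2Ah^d,$$
which contradicts (3.1). For every such $V_0$, the means of $F$ on the $m$-tame boxes are therefore nonnegative.

Since $d\ge2$, points have zero capacity. Hence there is $u\in C_0^\infty(\mathbb R^d\setminus\ell\mathbb Z^d)$ with $\Vert u\Vert=1$ and $\Vert\nabla u\Vert\le1$. We choose $V_0$ as above, supported so close to $\ell\mathbb Z^d$ that $V_0u=0$. Then $\langle Op_h(F)u,u\rangle\le(1-2A)h^2\le-Ah^2$. $\square$

*Proof of Theorem 1.4.* On the real functions of $C_0^\infty(\mathbb R^{2d})$, consider the linear form $\mu(F)={\rm Tr}(\Gamma\,Op_h(F))$ and the sublinear functionals
$$\pi_1(F)=R(2\pi h)^{-d}\int\max(F,0),\qquad\pi_2(F)=Ch^2[F]_N\,{\rm Tr}\,\Gamma.$$
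Since $0\le\Gamma\le I$, Theorem 1.1 applied to $-F$ gives $\mu\le\pi_1+\pi_2$. We extend $(F,F)\mapsto\mu(F)$ from the diagonal of the product space by the Hahn–Banach theorem. This gives $\mu=\mu_1+\mu_2$, with $\mu_j\le\pi_j$.

The inequality $\mu_1\le\pi_1$ means that $\mu_1(F)=\int Fp$ for a function $p$ with $0\le p\le R(2\pi h)^{-d}$. The inequality $\mu_2\le\pi_2$ is then (1.5).

Finally, apply (1.5) to $F_s(X)=F(X/s)$, where $F$ is radial, nonincreasing and equal to $1$ near the origin. As $s\to\infty$, $[F_s]_N$ tends to $0$, and the operators $Op_h(F_s)$ remain bounded and tend weakly to $I$. Hence $\int p={\rm Tr}\,\Gamma$. $\square$

*Proof that Theorem 1.1 fails for $0<\gamma<1/2$.* Let $w\in C_0^\infty(\mathbb R)$ and $\phi\in C_0^\infty(\mathbb R^{2d-2})$ take their values in $[0,1]$ and be equal to $1$ near the origin, with $\phi=1$ if $d=1$. For small $s>0$, set
$$F=\xi_1^2-h^2s\,w(x_1)\,\phi(Y').$$
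The operator $-d^2/dx^2-sw/2$ has an eigenvalue below $-cs^2$, as the test function $e^{-c's|x|}$ shows. By Weyl's law, $Op_h(\phi)$ has at least $ch^{1-d}$ eigenvalues above $1/2$ for small $h$. Hence $Op_h(F)$ has at least $ch^{1-d}$ eigenvalues below $-cs^2h^2$.

On the other hand, $h^2[F]_N=O(h^4)$ and $\int F_-^\gamma\le C(h^2s)^{\gamma+1/2}$. If (1.3) held for some $R$, $C$ and $N$, letting $h\to0$ would give $s^{2\gamma}\le C's^{\gamma+1/2}$ for all small $s$. This forces $\gamma\ge1/2$. $\square$
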